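\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\E}{\mathop{\mathbf{E}}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sens}{\mathsf{Sens}}
\newcommand{\EMD}{\mathsf{EMD}}
\newcommand{\Ham}{\mathsf{Ham}}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\sdp}{\mathsf{sdp}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\Sol}{\mathsf{Sol}}
\newcommand{\Dec}{\mathsf{Dec}}
\newcommand{\coll}{\mathsf{coll}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\Inf}{\mathsf{Inf}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\tr}{\mathrm{tr}}

\title{Semidefinite Programming Is the Threshold\\ for H\"older-Stable Approximation of Every CSP}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

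\begin{abstract}
The sensitivity of an algorithm is the distance its output moves when part of the input is deleted. We show that, for every finite maximum constraint satisfaction problem (CSP), the response to a batch of deletions changes sharply at the integrality gap of the basic semidefinite program. Every weaker approximation guarantee is attained by a polynomial-time algorithm whose output on $n$ variables moves by $O(\sqrt{kn\log n})$ under any $k$ deletions. For every stronger guarantee and every algorithm, efficient or not, some $n^{1-\delta}$ deletions move the output by $\Omega(n)$. For maximum cut, the threshold is the Goemans--Williamson constant. No complexity assumption is used.

For a single deletion, we obtain a dichotomy over all finite domains. Satisfiable instances can be $(1-\eps)$-approximated with sensitivity $O(\sqrt{n\log n})$ if the language has bounded width, and require sensitivity $\Omega(n)$ otherwise. We also show that every $(2-\eps)$-approximation for minimum vertex cover has polynomial sensitivity, whereas ratio $2$ is attainable with constant sensitivity.
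\end{abstract}

\section{Introduction}

Varma and Yoshida~\cite{VY} proposed to measure the stability of an algorithm by its \emph{sensitivity}: the earth mover's distance, under the Hamming metric, between its outputs before and after an input element is deleted. Exact algorithms are often unstable, and approximation can remove the instability. For example, minimum vertex cover has a $2$-approximation with sensitivity $O(1)$~\cite{CHK,VY}, and a random cut is a $1/2$-approximate maximum cut with sensitivity zero.

Fleming and Yoshida~\cite{FY} showed that approximation does not always help. By adapting the proof of the PCP theorem, they obtained $n^{\Omega(1)}$ lower bounds for approximating CSPs, maximum cut and vertex cover within some ratio close to one. Yoshida and Zhang~\cite{YZ} used locally testable codes to obtain linear bounds for several CSPs, again at ratios close to one. Fleming, Hopkins and Yoshida~\cite{FHY} treated label cover with low soundness, and set cover.

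These results leave open \emph{where} stable approximation ends. For maximum cut, nothing in them distinguishes ratio $0.6$ from ratio $0.99$. The corresponding question about running time has a complete answer: by Raghavendra's theorem~\cite{Rag} and the recent proof of the Unique Games Conjecture~\cite{UG}, the basic semidefinite program (SDP) gives the best ratio for every CSP. There is no evident reason for stability to have the same threshold. A stable algorithm may run for unlimited time, and an optimal SDP solution may change drastically when one constraint is deleted.

\subsection{Our Contributions}

\subsubsection{A Threshold for Every CSP}

Let $\Sens_k(A,n)$ be the largest distance that the output of $A$ moves when at most $k$ constraints are deleted from an instance on $n$ variables. Thus $\Sens_1$ is the usual sensitivity, and $\Sens_k\le k\,\Sens_1$. A \emph{$(c,s)$-algorithm} satisfies an $s$-fraction of the constraints in expectation whenever a $c$-fraction can be satisfied. The \emph{gap curve} of a constraint language $\Gamma$ is
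\[
 s_\Gamma(c)=\inf\{\opt(I):\sdp(I)\ge c\}.
\]

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a finite constraint language over a finite domain, and let $0<c<1$.
\begin{enumerate}
\item[(a)] If $s<s_\Gamma(c)$, there is a polynomial-time $(c,s)$-algorithm $A$ with $\Sens_k(A,n)=O(\sqrt{kn\log n})$ for all $k$ and $n$.
\item[(b)] If $s>s_\Gamma(c)$, there is $\delta>0$ such that, for infinitely many $n$, every $(c,s)$-algorithm $A$ has $\Sens_k(A,n)=\Omega(n)$ for $k=n^{1-\delta}$. In particular, its sensitivity is $\Omega(n^\delta)$. This holds for randomized algorithms of unlimited running time, and on instances of bounded degree.
\end{enumerate}
\end{theorem}

Call $A$ \emph{H\"older stable} if $\Sens_k(A,n)/n\le (k/n)^{\Omega(1)}\log^{O(1)}n$. The theorem says that H\"older-stable algorithms exist below the gap curve and do not exist above it. By~\cite{Rag,UG}, the same is true of randomized polynomial-time algorithms unless $\mathsf{NP}\subseteq\mathsf{BPP}$. So, for $c<1$ and off the curve itself, \emph{a guarantee can be achieved stably exactly when it can be achieved efficiently}.

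Both parts also hold for approximation ratios, with threshold $\inf_I\opt(I)/\sdp(I)$. The best-known case is the following, where $\alpha_{\rm GW}\approx0.878$ is the constant of Goemans and Williamson~\cite{GW}.

\begin{theorem}\label{thm:cut}
For every $\eps>0$, maximum cut has a polynomial-time $(\alpha_{\rm GW}-\eps)$-approximation with $\Sens_k=O(\sqrt{kn\log n})$. There is $\delta=\delta(\eps)>0$ such that every $(\alpha_{\rm GW}+\eps)$-approximation has $\Sens_{n^{1-\delta}}=\Omega(n)$, even on simple graphs of bounded degree.
\end{theorem}

To our knowledge, no algorithm with sensitivity $o(n)$ was previously known to achieve a constant ratio above $1/2$ on all graphs.

\subsubsection{Thresholds for a Single Deletion}

Our next result determines which CSPs can be almost satisfied with sublinear sensitivity. A language has \emph{bounded width} if local consistency checking decides its satisfiability problem.

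\begin{theorem}\label{thm:dichotomy}
Let $\Gamma$ be a finite constraint language over a finite domain. If $\Gamma$ has bounded width, then for every $\eps>0$ there is a polynomial-time $(1,1-\eps)$-algorithm with sensitivity $O(\sqrt{n\log n})$. Otherwise, for some $\eps>0$, every $(1,1-\eps)$-algorithm has sensitivity $\Omega(n)$ on satisfiable instances.
\end{theorem}

For vertex cover, the sensitivity jumps from constant to polynomial exactly at ratio two.

\begin{theorem}\label{thm:vc}
For every $\eps>0$ there is $\delta>0$ such that every $(2-\eps)$-approximation for minimum vertex cover has sensitivity $\Omega(n^\delta)$, even on graphs of bounded degree.
\end{theorem}

\subsection{Proof Overview}

\paragraph{The algorithm.}
We move the instance-dependent SDP constraints into the objective and add a small multiple of the von Neumann entropy of the Gram matrix $X$. Entropy controls the Frobenius distance between the \emph{square roots} of two matrices. The columns of $\sqrt X$ therefore form an SDP solution whose vectors move little. We round them by a random rule that looks at one variable at a time and does not depend on the instance.

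\paragraph{Shared lists.}
The hard instances $I_y$ are indexed by $y\in\{0,1\}^N$. We attach to each assignment a polynomial-size list of strings. If an assignment is good for $I_y$, then its list and the list of any nearby assignment have a common member close to $y$. Now perturb a random $y$ slightly. A stable algorithm would keep such a member with constant probability. But any fixed string is close to an exponentially small fraction of all $y$, and small sets in the noisy cube expand. This gives a contradiction.

\paragraph{Repetition and unique games.}
The obstacle to parallel repetition noted in~\cite{FY} is that one edit becomes polynomially many. We track the \emph{fraction} of constraints changed, which grows only by a constant factor. The choices made by the decoder need not be stable either, because we put all their outcomes in the list. In this way we carry shared lists through parallel repetition, the unique games test of~\cite{UG}, and the dictatorship test of~\cite{Rag}.

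NP-hardness alone says nothing about sensitivity, so we cannot use the main theorem of~\cite{UG} as a black box. We use one finite lemma from that preprint (Theorem~\ref{thm:gadget}) and give the soundness analysis in full.

\subsection{Discussions}

Theorem~\ref{thm:main} is sharp for batches of deletions. For $k=1$, its bounds $O(\sqrt{n\log n})$ and $\Omega(n^\delta)$ do not separate the two sides, since $\delta$ is small. The subexponential algorithm for unique games~\cite{ABS} suggests that a small exponent may be unavoidable for some languages. We leave open the exact exponent, the full curve at $c=1$, and whether bounded width permits polylogarithmic sensitivity.

\subsection{Related Work}

Wang and Yoshida~\cite{WY} proved a bounded-width dichotomy for \emph{Boolean} languages and \emph{average} sensitivity, with bounds $O(\log n)$ and $\Omega(n)$. Their result implies the Boolean case of the lower bound in Theorem~\ref{thm:dichotomy}, but their upper bound does not cover worst-case deletions. Pinning the message of a locally testable code is the idea of Yoshida and Zhang~\cite{YZ}, who also asked whether dictatorship tests can yield sensitivity lower bounds. Theorem~\ref{thm:main}(b) shows that they can.

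Regularized linear programs have been used for stability before~\cite{KY}, and von Neumann entropy underlies matrix multiplicative weights~\cite{AK}. Our rounding adapts that of Raghavendra and Steurer~\cite{RS}. The repetition argument adapts Dinur and Steurer~\cite{DS}. The test in Section~\ref{sec:ug} and the extraction of two provers from it follow~\cite{UG}, which builds on~\cite{KS,KMS17,DKKMS,BKS,KMS}. What we add there is the conclusion about shared lists.

\section{Preliminaries}

Hidden constants may depend on the language and on the approximation guarantee. Lower bounds are asserted for infinitely many $n$, and all guarantees are in expectation.

\paragraph{CSPs and sensitivity.}
A language $\Gamma$ is a finite nonempty set of nonempty relations of arity at most $r$ over a domain $\Sigma$ of size $q\ge2$. An instance $I$ has $n\ge2$ variables and a list of $m$ constraints $e=(R_e;i_1,i_2,\dots)$ with $R_e\in\Gamma$. Constraints may repeat, and so may variables in a scope. We write $\val_I(\sigma)$ for the fraction of constraints satisfied by $\sigma$, and $\opt(I)$ for its maximum.

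The distance $\EMD$ between two random assignments is the minimum expected Hamming distance over their couplings. An algorithm outputs a random assignment on every instance. We define $\Sens_k(A,n)$ as the supremum of $\EMD(A(I),A(I'))$, where $I$ has $n$ variables and $I'$ arises from $I$ by deleting at most $k$ constraints.

\paragraph{The basic SDP.}
A solution consists of a unit vector $v_0$, vectors $v_{i,a}$ for $i\in[n]$ and $a\in\Sigma$, and a distribution $\mu_e$ on tuples for each constraint $e$. For all positions $j,l$ of $e$ and all $a,b\in\Sigma$, we require
\begin{equation}\label{eq:sdp}
 \langle v_{i_j,a},v_{i_l,b}\rangle=\Pr_{x\sim\mu_e}[x_j=a,\ x_l=b],
 \qquad \langle v_{i_j,a},v_0\rangle=\Pr_{x\sim\mu_e}[x_j=a].
\end{equation}
The maximum of $\E_e\mu_e(R_e)$ is $\sdp(I)$, which is at least $\opt(I)$. The equations force the vectors of each non-isolated variable to be orthogonal and to sum to $v_0$.

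\begin{theorem}[Robustness of the SDP~\cite{RS}]\label{thm:robust}
For every $\eps>0$ there is $\zeta=\zeta(\eps,q,r)>0$ with the following property. If a unit vector $v_0$, vectors $v_{i,a}$ and distributions $\mu_e$ satisfy every equation~\eqref{eq:sdp} up to error $\zeta$, then $\sdp(I)\ge\E_e\mu_e(R_e)-\eps$.
\end{theorem}

Repeated variables are harmless here, since the approximate equations force $\mu_e$ to respect the repetitions with probability $1-O(\zeta)$.

The function $s_\Gamma$ is nondecreasing on $[0,1]$. Disjoint unions of instances, replicated to have equally many constraints, show that it is midpoint convex. Hence it is convex, and continuous on $(0,1)$.

\paragraph{Locally testable codes.}
We use the following codes; see also~\cite{DELLM} for $p=2$.

\begin{theorem}[\cite{PK}]\label{thm:ltc}
For every prime $p$ and infinitely many $N$, there is a linear code over $\F_p$ of dimension $N$, length $N'=O(N)$ and distance $\Omega(N)$, defined by $\Theta(N)$ nonzero checks of weight $O(1)$, such that a word at distance $D$ from the code violates an $\Omega(D/N)$-fraction of the checks.
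\end{theorem}

Order the coordinates so that the first $N$ of them, the \emph{message}, determine the codeword. The \emph{pins} for $y\in\{0,1\}^N$ are the equations $x_i=y_i$ for $i\in[N]$. Let $\Dec(x)$ be the message of a codeword nearest to $x$. All ties in this paper are broken by fixed rules. Testability and distance give the following.

\begin{fact}\label{fact:dec}
There is $\eps_0>0$, independent of $N$, such that the following holds. If $x$ violates at most an $\eps_0$-fraction of the checks and of the pins for $y$, and $\Ham(x,x')\le\eps_0N'$, then $\Dec(x)=\Dec(x')$ and $\Ham(\Dec(x),y)\le N/10$.
\end{fact}

\section{A Stable SDP Algorithm}\label{sec:alg}

This section shows that every linear bound on the integrality gap can be achieved stably.

\begin{theorem}\label{thm:alg}
Let $\alpha\ge0$ and $\beta$ satisfy $\opt(I)\ge\alpha\,\sdp(I)-\beta$ for all instances of $\Gamma$. For every $\eps>0$, there is a polynomial-time algorithm $A$ with
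\[
 \E\val_I(A(I))\ge\alpha\,\sdp(I)-\beta-\eps
 \quad\text{and}\quad \Sens_k(A,n)=O(\sqrt{kn\log n}).
\]
\end{theorem}

It suffices to achieve loss $O(\eps)$ for small $\eps$. Adding $\eps$ to both $\alpha$ and $\beta$, we may assume $\alpha>0$.

\subsection{Rounding Independently of the Instance}

Given vectors and a constraint $e$, let $\mathrm{err}_e(\mu)$ be the largest error in the equations~\eqref{eq:sdp} for $e$ when $\mu_e=\mu$. For a penalty $\lambda\ge1$, put
\[
 \phi_e=\max_\mu\big(\mu(R_e)-\lambda\,\mathrm{err}_e(\mu)\big).
\]
The expression being maximized is jointly concave in $\mu$ and the inner products. So $\phi_e$ is a concave function of the inner products. It is also $\lambda$-Lipschitz in the maximum norm.

\begin{lemma}\label{lem:round}
There is $\lambda=\lambda(\eps,\alpha,\beta,\Gamma)$ with the following property. Fix a unit vector $v_0$ and a finite set $Y$ of variables, each carrying $q$ arbitrary vectors. Then there is a random map $g:Y\to\Sigma$ such that every constraint $e$ on $Y$ satisfies
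\[
 \Pr[g\text{ satisfies }e]\ge\alpha\phi_e-\beta-\eps.
\]
\end{lemma}
\begin{proof}
Take $\zeta$ from Theorem~\ref{thm:robust} for loss $\eps/\alpha$, and take $\lambda$ with $\alpha(1-\lambda\zeta)\le\beta$. Let $J$ be any instance on $Y$. Let $J'$ consist of the constraints whose maximizing $\mu$ has error at most $\zeta$. By Theorem~\ref{thm:robust} and the hypothesis, applied to $J'$, some assignment satisfies at least $\sum_{e\in J'}(\alpha\phi_e-\beta-\eps)$ constraints. The corresponding terms for $e\notin J'$ are negative, so the bound remains true with the sum over all of $J$.

Thus, against every rational distribution on the finitely many constraints on $Y$, some assignment meets the desired inequality on average. Continuity and the minimax theorem finish the proof.
\end{proof}

\subsection{Entropy and Square Roots}

For a positive semidefinite matrix $\rho$ of trace one, let $S(\rho)=-\tr(\rho\ln\rho)$. The next inequality is a standard use of the distributions of Nussbaum and Szko{\l}a~\cite{NS}.

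\begin{lemma}\label{lem:entropy}
If $\tau=(\rho+\rho')/2$, then $S(\tau)-\frac12(S(\rho)+S(\rho'))\ge\frac14\|\sqrt\rho-\sqrt{\rho'}\|_F^2$.
\end{lemma}
\begin{proof}
The left side equals $\frac12D(\rho\|\tau)+\frac12D(\rho'\|\tau)$, where $D(\rho\|\tau)=\tr\,\rho(\ln\rho-\ln\tau)$. Let $(a_i,u_i)$ and $(b_j,w_j)$ be the eigenpairs of $\rho$ and $\tau$. Then $P_{ij}=a_i\langle u_i,w_j\rangle^2$ and $Q_{ij}=b_j\langle u_i,w_j\rangle^2$ are probability distributions, and
\[
 D(\rho\|\tau)=\mathrm{KL}(P\|Q)\ge\sum_{i,j}\big(\sqrt{P_{ij}}-\sqrt{Q_{ij}}\big)^2=\|\sqrt\rho-\sqrt\tau\|_F^2.
\]
The same holds for $\rho'$. Now use $x^2+y^2\ge(x+y)^2/2$ and the triangle inequality.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:alg}}

Let $\mathcal X$ be the set of positive semidefinite matrices indexed by $[n]\times\Sigma$ such that $X_{ia,ib}=0$ for $a\ne b$ and $\sum_{a,b}X_{ia,jb}=1$ for all $i,j$. These are the Gram matrices in which the vectors of each variable are orthogonal and sum to a common unit vector $v_0$. The set $\mathcal X$ is convex and does not depend on the constraints. On it, $\tr X=n$ and $-2\lambda\le\phi_e(X)\le1$. Define
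\[
 \Psi_I(X)=\frac1m\sum_e\phi_e(X)+\frac{\eps}{\ln(nq)}\,S(X/n).
\]
The second term lies in $[0,\eps]$. For large integer constants $d$ and $h$, the algorithm is as follows.
\begin{enumerate}
\item Find $X\in\mathcal X$ that maximizes $\Psi_I$ up to error $\eps/m$. Let $v_{i,a}$ be the columns of $\sqrt X$, and put $p_{i,a}=\|v_{i,a}\|^2$.
\item Sample a $d\times nq$ matrix $G$ with independent $N(0,1/d)$ entries. Put
\[
 u_{i,a}=\Big(p_{i,a},\ G\big(v_{i,a}-p_{i,a}\textstyle\sum_bv_{i,b}\big)\Big)\in\mathbb R^{1+d}.
\]
\item Sample $\theta\in[0,1)$ uniformly. Clip each coordinate of each $u_{i,a}$ to $[-2,2]$, and replace the result $x$ by $\lfloor hx+\theta\rfloor/h$. Variable $i$ now carries a point $\bar u_i$ of the constant-size set $Y=([-2,2]\cap h^{-1}\mathbb Z)^{(1+d)q}$.
\item Sample $g$ from Lemma~\ref{lem:round} for $Y$ and the unit vector $(1,0,\dots,0)$. Give variable $i$ the value $g(\bar u_i)$, or a fixed value if $i$ is isolated.
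\end{enumerate}
Step 1 is concave maximization, and the ellipsoid method solves it in polynomial time in the affine hull of $\mathcal X$. The Gram matrix of a uniformly random assignment serves as an interior point. Carrying out the other steps with polynomially many bits of precision changes the output law negligibly.

\paragraph{Approximation.}
An optimal SDP solution, extended to the isolated variables, lies in $\mathcal X$. Hence $\E_e\phi_e(X)\ge\sdp(I)-2\eps$. Each $\langle u_{i,a},u_{j,b}\rangle$ has mean $X_{ia,jb}$ and variance at most $2/d$. Fix $e$. For $d$ and then $h$ large, with probability at least $1-\eps$, no vector of $e$ is clipped and Steps 2 and 3 change each inner product in~\eqref{eq:sdp} by at most $\eps/\lambda$. In that case $\phi_e$ changes by at most $\eps$. By Lemma~\ref{lem:round}, $e$ is satisfied with probability at least $\alpha\phi_e(X)-\beta-O(\eps)$.

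\paragraph{Sensitivity.}
Let $I'$ arise by deleting $k\ge1$ constraints, and use primes for its data. If $k>m/2$, at most $\min\{n,rm\}\le\sqrt{2rkn}$ variables are non-isolated, and we are done.

Otherwise, $|\Psi_I-\Psi_{I'}|=O(k/m)$ on $\mathcal X$. So both $X$ and $X'$ maximize $\Psi_I$ up to error $O(k/m)$. Compare them with their midpoint. Concavity of the $\phi_e$ and Lemma~\ref{lem:entropy} give
\[
 \frac{\eps}{4n\ln(nq)}\,\|\sqrt X-\sqrt{X'}\|_F^2=O(k/m).
\]
With $D_i^2=\sum_a\|v_{i,a}-v'_{i,a}\|^2$, this says $\sum_iD_i^2=O(kn\log n/m)$.

Use the same $G$, $\theta$ and $g$ in both runs. All the vectors $v_{i,a}$ and their sums have norm at most one, so $\E\|u_{i,a}-u'_{i,a}\|_1=O(D_i)$. Step 3 separates coordinates $x,x'$ with probability at most $h|x-x'|$. Hence $\Pr[\bar u_i\ne\bar u_i']=O(D_i)$. By Cauchy--Schwarz, the at most $rm$ variables that are non-isolated in both instances contribute
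\[
 O\Big(\sqrt{rm}\cdot\sqrt{kn\log n/m}\Big)=O(\sqrt{kn\log n}).
\]
At most $\min\{n,rk\}\le\sqrt{rkn}$ variables are isolated in only one instance. \qed

\section{Lower Bounds from Shared Lists}

\subsection{Short Lists Cannot Follow the Input}

All our lower bounds end with the following lemma.

\begin{lemma}\label{lem:lists}
For each $y\in\{0,1\}^N$, fix a distribution on subsets of $\F_p^N$ of size at most $B$. Let $y$ be uniform, and obtain $y'$ by flipping each bit independently with probability $\rho\le1/2$. Given $(y,y')$, let $(L,L')$ be any coupling of their two distributions. Then
\[
 \Pr\big[\text{some }\hat y\in L\cap L'\text{ is within distance }N/4\text{ of both }y\text{ and }y'\big]\le Be^{-\rho N/8}.
\]
\end{lemma}
\begin{proof}
Put $f_{\hat y}(y)=\Pr[\hat y\in L\mid y]\cdot\mathbf 1[\Ham(\hat y,y)\le N/4]$. By Hoeffding's inequality, the support of $f_{\hat y}$ has measure at most $e^{-N/8}$. The small-set expansion theorem~\cite[Section 9.5]{OD} gives $\Pr[y,y'\in S]\le\Pr[y\in S]^{1+\rho}$ for every set $S$. Hence the probability in the statement is at most
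\[
 \sum_{\hat y}\E\min\{f_{\hat y}(y),f_{\hat y}(y')\}
 =\sum_{\hat y}\int_0^1\Pr[f_{\hat y}(y)>x,\ f_{\hat y}(y')>x]\,dx
 \le e^{-\rho N/8}\sum_{\hat y}\E f_{\hat y}(y).
\]
The last sum is at most $B$.
\end{proof}

\subsection{Parallel Repetition}\label{sec:rep}

Fix a binary code from Theorem~\ref{thm:ltc}. A \emph{question} $e$ is a triple consisting of a check, an index $i\in[N]$ and an index $i'\in[N']$. The set $Q$ of questions has size $O(N^3)$. Each question has the same constant number $w$ of \emph{slots}, and slot $j$ names a coordinate $v(e,j)\in[N']$. The first $w-2$ slots carry the check, padded with zero coefficients. The last two name $i$ and $i'$.

Let $\Sol_y(e)\subseteq\F_2^w$ be the set of slot values that satisfy the check and give slot $w-1$ the value $y_i$. It is an affine space of dimension $w-2\ge1$. A word $x$ induces slot values $x|_e$.

A \emph{strategy of length $d$} is a map $a:Q^d\to(\F_2^w)^d$. It is \emph{valid for $y$} if its answer to $(e_1,\dots,e_d)$ always lies in $\prod_l\Sol_y(e_l)$. Choose the pairs $(e_l,j_l)\in Q\times[w]$ independently and uniformly. The \emph{agreement} of $a$ is the best probability with which a second prover, who sees only the coordinates $v(e_l,j_l)$, guesses the values that $a$ gives to all $d$ chosen slots.

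\begin{lemma}\label{lem:rep}
Each strategy $a$ of length $d$ has a list $L(a)$ of $N^{O(d)}$ messages, determined by $a$ alone, with the following property. For every $\alpha>0$ there are $d_0$ and $\gamma_0>0$, independent of $N$, such that if
\begin{itemize}
\item $d\ge d_0$, and $a$ is valid for $y$ and has agreement at least $\alpha$, and
\item a strategy $a'$ differs from $a$ on at most a $\gamma_0$-fraction of $Q^d$,
\end{itemize}
then $L(a)\cap L(a')$ contains a message within distance $N/10$ of $y$.
\end{lemma}

For $g:Q\times\F_2^w\to\mathbb R$, define
\[
 Tg(e)=\sum_zg(e,z),\qquad
 Gg(v,b)=\E_{e,j}\Big[\sum_{z:z_j=b}g(e,z)\ \Big|\ v(e,j)=v\Big].
\]
Norms are $L^2$ norms, with the laws of $e$ and $v=v(e,j)$ on questions and counting measure on answers. Let $x_g(v)$ be a bit $b$ that maximizes $Gg(v,b)$.

\begin{lemma}\label{lem:frac}
If $g\ge0$, then $\|Gg\|\le\|Tg\|$. Moreover, there is $\eta_0>0$ such that the following holds. Let $g\ge0$ be nonzero, with each $g(e,\cdot)$ supported on $\Sol_y(e)$, and suppose
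\[
 \|Tg\|^2-\|Gg\|^2+\|Gg-Gg'\|^2\le\eta_0\|Tg\|^2.
\]
Then $\Dec(x_g)=\Dec(x_{g'})$, and this message is within distance $N/10$ of $y$.
\end{lemma}
\begin{proof}
Put $s(v)=\E[Tg(e)\mid v]=Gg(v,0)+Gg(v,1)$ and $\mu(v)=\min_bGg(v,b)$. The first claim follows from
\[
 \|Tg\|^2-\|Gg\|^2=\E(Tg(e)-s(v))^2+2\E[Gg(v,0)\,Gg(v,1)].
\]
For the second, normalize $\|Tg\|=1$. Then $\E(Tg(e)-s(v))^2\le\eta_0$ and $\E\mu\le\sqrt{\eta_0}$.

Looking at the last two slots, $Tg(e)$ is within $\sqrt{w\eta_0}$ in norm of both $s(i)$ and $s(i')$. These two are independent, so each has variance at most $\E(s(i)-s(i'))^2\le4w\eta_0$. Thus $Tg$ and $s$ are within $O(\sqrt{\eta_0})$ in norm of the constant $1$. Each is at least $1/2$ except with probability $O(\eta_0)$.

If $x_g|_e\notin\Sol_y(e)$, every $z$ in the support of $g(e,\cdot)$ disagrees with $x_g$ in some slot. The expected mass of disagreeing $z$ is at most $w\E\mu$. So $x_g|_e\notin\Sol_y(e)$ has probability $O(\sqrt{\eta_0})$.

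If $x_g(v)\ne x_{g'}(v)$, then $s(v)\le2\mu(v)+\sum_b|Gg(v,b)-Gg'(v,b)|$. This also has probability $O(\sqrt{\eta_0})$. Each coordinate $v$ has probability at least $1/(wN')$, so Fact~\ref{fact:dec} applies when $\eta_0$ is small.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rep}]
Identify $a$ with the indicator of its graph in $(Q\times\F_2^w)^d$. For $l\in[d]$, consider $(G^{\otimes(l-1)}\otimes\mathrm{Id}\otimes T^{\otimes(d-l)})a$. Fixing all its arguments outside position $l$ to a value $\omega$ gives a nonnegative function $g_{l,\omega}$ on $Q\times\F_2^w$. Let $L(a)$ consist of the messages $\Dec(x_{g_{l,\omega}})$ for all $l$ and $\omega$. There are at most $d(2N'+|Q|)^d$ of them.

Put $W_l=G^{\otimes l}\otimes T^{\otimes(d-l)}$. Integrating over $\omega$ with the measures above gives
\[
 \int\|Tg_{l,\omega}\|^2=\|W_{l-1}a\|^2,\qquad\int\|Gg_{l,\omega}\|^2=\|W_la\|^2.
\]
So $\|W_la\|^2$ is nonincreasing in $l$. It starts at $1$, and by Cauchy--Schwarz against the second prover's strategy it ends at no less than $\alpha^2$. Choose $l$ where it drops by at most $1/d$.

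The function $W_l(a-a')$ takes values in $[-1,1]$ and has $L^1$ norm at most $2\gamma_0$. Writing $g'_{l,\omega}$ for the functions obtained from $a'$, we get
\[
 \int\Big(\|Tg_{l,\omega}\|^2-\|Gg_{l,\omega}\|^2+\|Gg_{l,\omega}-Gg'_{l,\omega}\|^2\Big)
 \le\frac{1/d+2\gamma_0}{\alpha^2}\int\|Tg_{l,\omega}\|^2.
\]
If $1/d_0+2\gamma_0\le\eta_0\alpha^2$, some $\omega$ satisfies the hypothesis of Lemma~\ref{lem:frac}.
\end{proof}

\section{Unique Games and Sensitivity}\label{sec:ug}

We now construct unique games whose labelings have shared lists. All spaces in this section are finite and over $\F_2$. We use two known results.

\begin{theorem}[Latent alphabet gadget~\cite{UG}]\label{thm:gadget}
For every $p_0>0$ there is $r_0$ such that, for every sufficiently large $\ell$, there are a space $V\supseteq K=\F_2^\ell$, a map $C:V\to K$ and a distribution $\nu$ on $V$ with these properties:
\begin{enumerate}
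\item $C(x+\kappa)=C(x)+\kappa$ for all $x\in V$ and $\kappa\in K$.
\item $\Pr[C(x+a)\ne C(x)]\le p_0$ for independent uniform $x\in V$ and $a\sim\nu$.
\item Every linear map $S$ on $V$ with $\mathrm{rank}(S|_K)\ge r_0$ has $\Pr_{a\sim\nu}[Sa=0]\le7/8$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Shortcode expansion~\cite{KMS,BKS}; see~\cite{EKL}]\label{thm:short}
For every $\eta>0$ there are $r_1$ and $\alpha_1>0$ such that the following holds whenever $\dim K$, and then $\dim X$, are sufficiently large. Let $\mathcal S\subseteq\Hom(X,K)$ be nonempty. Suppose $\Pr[B+\kappa l\in\mathcal S]\ge\eta$ for independent uniform $B\in\mathcal S$, $\kappa\in K$ and $l\in X^*$. Then there are $X_0\le X$ of dimension at most $r_1$ and $K_0\le K$ of codimension at most $r_1$ such that $\mathcal S$ has density at least $\alpha_1$ in some coset of $\Hom(X/X_0,K_0)$.
\end{theorem}

\subsection{The Game}

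The parameters are a gadget $(V,K,C,\nu)$ and integers $h$ and $t$. For $U=(e_1,\dots,e_t)\in Q^t$, put $\Sol_y(U)=\prod_i\Sol_y(e_i)\subseteq\F_2^{wt}$. Let $\mathcal A$ be the space of affine maps $\F_2^{wt}\to V$. For $M\in\mathcal A$, define the affine map $M_U:\F_2^{N'}\to V$ by $M_U(x)=M(x|_{e_1},\dots,x|_{e_t})$.

A \emph{center} is a uniform pair $(U,M)\in Q^t\times\mathcal A$. A random \emph{$y$-neighbor} of this center is
\[
 P=\Big(M+M^\circ+\sum_{j=1}^ha_jl_j\Big)_U.
\]
Here $a_j\sim\nu$, each $l_j:\F_2^{wt}\to\F_2$ is a uniform affine function, and $M^\circ$ is uniform among the maps in $\mathcal A$ that vanish on $\Sol_y(U)$. All choices are independent. We sample $M^\circ$ as a combination of the $2t$ equations defining $\Sol_y(U)$, with uniform coefficients in $V$. This gives the following.

\begin{fact}\label{fact:local}
The random choices can be made without knowing $y$. Once they are made, the linear part of $P$ does not depend on $y$, and its constant term depends only on the at most $t$ bits of $y$ pinned in $U$. For a random center, $P$ has the same law as $M_U$.
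\end{fact}

A \emph{labeling} assigns to each affine map $P:\F_2^{N'}\to V$ a label $f(P)\in K$, subject to $f(P+\kappa)=f(P)+\kappa$ for $\kappa\in K$. Let $\coll_y(f)$ be the probability that two independent $y$-neighbors of a random center have the same label. Let $\dist(f,f')=\Pr_{U,M}[f(M_U)\ne f'(M_U)]$.

\begin{theorem}\label{thm:ug}
For all $\eps,\delta>0$, there are parameters and $\gamma\in(0,1/10)$, independent of $N$, with the following properties.
\begin{enumerate}
\item[(i)] For every $y$, there are a labeling and labels for the centers such that a random center and a random $y$-neighbor have the same label with probability at least $1-\eps$.
\item[(ii)] Each pair $(y,f)$ has a list $L(y,f)$ of $N^{O(1)}$ messages. If $\coll_y(f)\ge\delta$, $\dist(f,f')\le\gamma$ and $\Ham(y,y')\le\gamma N$, then $L(y,f)\cap L(y',f')$ contains a message within distance $N/10$ of $y$.
\end{enumerate}
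\end{theorem}

We choose the parameters in the following order. Take $h$ with $(7/8)^{2h}\le\delta/4$, and take $r_0$ for $p_0=\eps/h$. Put $\eta=2^{-r_0}\delta/4$. Take $r_1$ and $\alpha_1$ from Theorem~\ref{thm:short} for $\eta^2/16$. Take $\ell$ large enough for both theorems and for $2^{r_1-\ell}\le\alpha_1\eta/8$, and fix the gadget. Put $\tau=2^{-r_1\ell}\alpha_1\eta/8$. Finally, $t$ will be large and then $\gamma$ small.

\subsection{Large Fourier Coefficients}

Fix $y$, $f$ and $U$. Let $X\le\F_2^{1+wt}$ be the span of $\{(1,z):z\in\Sol_y(U)\}$, and let $X^\circ\le X$ consist of the vectors with first coordinate zero. Then $\dim X\ge t$, and every vector of $X\setminus X^\circ$ is $(1,z)$ for some $z\in\Sol_y(U)$.

We view affine maps as linear maps on $\F_2^{1+wt}$, so each $M\in\mathcal A$ has a restriction $M|_X\in\Hom(X,V)$. Define
\[
 u(B)=\Pr_M\big[f(M_U)=0\ \big|\ M|_X=B\big].
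\]
The definition of a labeling gives $\sum_{\kappa\in K}u(B+\kappa)=1$, where $\kappa$ denotes the constant affine map. In particular, $\E u=1/|K|$.

For $K_0\le V$, the characters of $\Hom(X,K_0)$ are $\chi_S(Z)=(-1)^{\tr(ZS)}$ with $S\in\Hom(K_0,X)$. For $K_0\le K$, put
\[
 \hat u_B(S)=\E_{Z\in\Hom(X,K_0)}u(B+Z)\chi_S(Z).
\]
Call $B$ \emph{$K_0$-heavy} if $|\hat u_B(S)|\ge\tau$ for some $S\in\Hom(K_0,X)$ whose image is not contained in $X^\circ$. This depends only on the coset $B+\Hom(X,K_0)$.

\begin{lemma}\label{lem:heavy}
Suppose the collision probability conditioned on $U$ is at least $\delta/2$. Then at least an $\eta/(8|K|)$-fraction of all $B\in\Hom(X,V)$ are $K_0$-heavy for some $K_0\le K$.
\end{lemma}
\begin{proof}
Expand $u=\sum_S\hat u(S)\chi_S$ over $S\in\Hom(V,X)$. Since $\chi_S(al)=(-1)^{l(Sa)}$, adding $al$ with uniform $l$ multiplies $\chi_S$ by $\Pr_a[Sa=0]$ on average. Adding $M^\circ$ resamples $M$ conditioned on $M|_X$. Each of the $|K|$ labels contributes equally to the collision probability, so
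\[
 \frac\delta2\le|K|\sum_S\hat u(S)^2\Pr_{a\sim\nu}[Sa=0]^{2h}.
\]
We have $|K|\sum_S\hat u(S)^2=|K|\E u^2\le1$. Hence the terms with $\mathrm{rank}(S|_K)\ge r_0$ contribute at most $\delta/4$. For uniform $B$, $\kappa\in K$ and $l\in X^*$, and $B'=B+\kappa l$, it follows that
\[
 \E[u(B)u(B')]=\sum_S\hat u(S)^2\,2^{-\mathrm{rank}(S|_K)}\ge\frac\eta{|K|}.
\]
Pairs with $\min\{u(B),u(B')\}<\eta/4$ contribute at most $\eta/(2|K|)$ to the left side.

Suppose the lemma fails. Let $\mathcal S$ consist of the $B$ that have $u(B)\ge\eta/4$ and are heavy for no $K_0$. Then
\[
 \Pr[B,B'\in\mathcal S]\ge\frac{\eta}{4|K|},\qquad\Pr[B\in\mathcal S]\le\frac4{\eta|K|}.
\]
The step from $B$ to $B'$ preserves cosets of $\Hom(X,K)$. So the part of $\mathcal S$ in one of these cosets satisfies Theorem~\ref{thm:short} with parameter $\eta^2/16$. We obtain $X_0$, $K_0$ and a point $B\in\mathcal S$ with
\[
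 \frac{\alpha_1\eta}4\le\E_{Z\in\Hom(X/X_0,K_0)}u(B+Z)=\sum_{S\in\Hom(K_0,X_0)}\hat u_B(S).
\]
The terms whose image lies in $X^\circ$ sum to the average of $u$ over $B+\Hom(X/(X_0\cap X^\circ),K_0)$. This set is invariant under adding constants from $K_0$, because constants vanish on $X^\circ$. So the average is at most $1/|K_0|\le\alpha_1\eta/8$. One of the at most $2^{r_1\ell}$ other terms is therefore at least $\tau$. Then $B$ is $K_0$-heavy, contradicting $B\in\mathcal S$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ug}}

For (i), let $x$ be the codeword with message $y$. Put $f(P)=C(P(x))$, and give $(U,M)$ the label $C(M_U(x))$. The value $M_U(x)$ is uniform, and $M^\circ_U(x)=0$. Each of the $h$ noise terms is added to an independent uniform value, so it changes $C$ with probability at most $p_0$. This proves (i).

We turn to (ii). The positive constants $c_1,c_2$ below do not depend on $t$ or $N$.

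\paragraph{The first prover.}
For each $K_0\le K$, fix a complement of $K_0$ in $V$. Write $M=H+Z$, where $Z$ takes values in $K_0$ and the \emph{hint} $H$ takes values in the complement. We define an answer $a(U,H)\in\Sol_y(U)$.

If $H|_X$ is $K_0$-heavy, let $S$ be the first witness, and let $\varsigma\in\{\pm1\}$ be the sign of $\hat u_{H|_X}(S)$. Take the first $\kappa\in K_0$ with $S\kappa\notin X^\circ$, and define $a$ by $S\kappa=(1,a(U,H))$. Otherwise, put $\varsigma=0$ and $S=0$, and answer with the first element of $\Sol_y(U)$.

This rule is defined for every $(y,f)$ and $K_0$. It uses only $K_0$, $H$, $\Sol_y(U)$ and the function $M\mapsto f(M_U)$. So if $a'$ is defined from $(y',f')$ with the same $K_0$, then
\begin{equation}\label{eq:close}
 \Pr_U[a(U,\cdot)\ne a'(U,\cdot)]\le(t+|\mathcal A|)\gamma.
\end{equation}

Since $\coll_y(f)\ge\delta$, Lemma~\ref{lem:heavy} applies to at least a $\delta/2$-fraction of all $U$. There are at most $2^{\ell^2}$ subspaces $K_0$, and $\varsigma$ and $S$ depend only on $(U,H|_X)$. Hence for some $K_0$, which we now fix,
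\begin{equation}\label{eq:corr}
 \E_{U,M}\big[\varsigma\cdot\mathbf 1[f(M_U)=0]\cdot\chi_S(Z)\big]
 \ge\frac\delta2\cdot\frac{\eta}{8|K|}\cdot2^{-\ell^2}\tau=:2c_1.
\end{equation}

\paragraph{The second prover.}
We change the law of $M$. Independently for each $i\in[t]$, with probability $\beta=t^{-2/3}$, \emph{project} position $i$: keep one uniform slot $j_i$ and discard its other slots. Let $\pi$ be the restriction to the kept slots. Put $M=\bar M\circ\pi$, where $\bar M=\bar H+\bar Z$ is a uniform affine map on the kept slots.

The new $M$ is still independent of $U$. Its constant term is uniform, and its $t$ blocks of coefficients are independent. Each block has $\chi^2$-divergence at most $\beta^2|V|^w$ from uniform. The total divergence is at most $(1+\beta^2|V|^w)^t-1$, which tends to zero. So for large $t$, the left side of~\eqref{eq:corr} is at least $c_1$ under the new law.

The second prover sees $\bar H$, the set of projected positions, the coordinates $v(e_i,j_i)$ at those positions, and the questions at all other positions. This view and $\bar Z$ determine $M_U$. The prover therefore knows the function $F(\bar Z)=\mathbf 1[f(M_U)=0]$.

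Let $\pi$ also preserve the first coordinate of $\F_2^{1+wt}$. Then $\chi_S(Z)=\chi_{\pi S}(\bar Z)$. Averaging over $\bar Z$ gives $\E[\varsigma\hat F(\pi S)]\ge c_1$, and hence $\E[\varsigma^2\hat F(\pi S)^2]\ge c_1^2$. The prover samples $S'$ with probability $\hat F(S')^2$, answering arbitrarily with the leftover probability. It then samples a uniform $\kappa'\in K_0$ and answers $S'\kappa'$ without its first coordinate. With probability at least $c_2=c_1^2/|K|$, this answer equals $\pi(a(U,H))$.

\paragraph{The lists.}
Call a position \emph{clean} if it is projected and the coefficient of its kept slot in $\bar H$ is zero. Positions are clean independently, each with probability at least $\beta/|V|$. Let $\Xi$ record the set $J$ of clean positions, the hint $H$, and the questions and projection choices outside $J$.

On a clean position, all coefficients of $H$ vanish whichever slot was kept. So, given $\Xi$, the pairs $(e_i,j_i)$ for $i\in J$ are independent and uniform. Restricting the answer $a(U,H)$ to $J$ gives a strategy $a_\Xi$ of length $|J|$ that is valid for $y$. The second prover's view is determined by $\Xi$ and the coordinates $v(e_i,j_i)$ for $i\in J$. Thus the expected agreement of $a_\Xi$ is at least $c_2$.

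Define $L(y,f)$ as the union of the lists $L(a_\Xi)$ over \emph{all} $K_0$ and all $\Xi$ with $J\ne\emptyset$. It depends only on $(y,f)$ and has size $N^{O(t)}$.

Take $d_0$ and $\gamma_0$ from Lemma~\ref{lem:rep} for $\alpha=c_2/2$. With probability at least $c_2/2$, the agreement of $a_\Xi$ is at least $\alpha$. Since $\beta t\to\infty$, we can fix $t$ so that $\Pr[|J|<d_0]\le c_2/8$. By~\eqref{eq:close} and Markov's inequality, we can then fix $\gamma$ so that $a_\Xi$ and $a'_\Xi$ differ on more than a $\gamma_0$-fraction of inputs with probability at most $c_2/8$. Some $\Xi$ therefore meets all hypotheses of Lemma~\ref{lem:rep}, which supplies the common message. \qed

\section{Max CSPs}

This section turns any SDP gap into a sensitivity lower bound.

\begin{theorem}\label{thm:lower}
Let $J$ be an instance of $\Gamma$ with $\sdp(J)>c$ and $\opt(J)<s$. There are $\delta_0,\xi>0$ such that, for infinitely many $n$, there is a family $\{I_y\}$ of instances of $\Gamma$ with these properties:
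\begin{enumerate}
\item All $I_y$ have $n$ variables, the same number $\Theta(n)$ of constraints, degree $O(1)$, and optimum at least $c$.
\item If $\E\val_{I_y}(A(I_y))\ge s$ for all $y$, then some $I_y$ and $I_{y'}$ differ in at most $n^{1-\delta_0}$ entries of their constraint lists and have $\EMD(A(I_y),A(I_{y'}))\ge\xi n$.
\item Two constraints of $I_y$ share at most one variable. If no scope of $J$ repeats a variable, then no scope of $I_y$ does.
\end{enumerate}
\end{theorem}

A constraint with repeated variables can be regarded as a relation of smaller arity on its distinct variables. The construction uses only the relations that occur in $J$, so we can translate back at the end. We therefore assume that no scope of $J$ has repetitions.

\subsection{The Reduction}

Let $\Delta(\Sigma)\subseteq\mathbb R^\Sigma$ be the set of distributions on $\Sigma$. We identify labels with point masses.

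\begin{theorem}[Dictatorship tests from SDP gaps~\cite{Rag}]\label{thm:dict}
For every such $J$ and every $\eta>0$, there are $\tau,\vartheta>0$ and a finite set $\mathcal M$ of distributions on $\Sigma$ with the following property. For every finite set $K$, there is a distribution $\mathcal D$ on tuples $(R;z_1,z_2,\dots)$, with $R$ a relation of $J$ and one $z_j\in\Sigma^K$ for each position of $R$, such that:
\begin{enumerate}
\item For every $\kappa\in K$, we have $\Pr[(z_j(\kappa))_j\in R]\ge\sdp(J)-\eta$.
\item Let $F:\Sigma^K\to\Delta(\Sigma)$. If labels drawn independently from the distributions $F(z_j)$ satisfy $R$ with probability greater than $\opt(J)+\eta$, then $\Inf_\kappa(F)\ge\tau$ for some $\kappa$.
\end{enumerate}
Here $\Inf_\kappa(F)$ is the maximum, over $\mu\in\mathcal M$, of the influence of coordinate $\kappa$ on the noisy function $T_{1-\vartheta}F$ under the product measure $\mu^K$.
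\end{theorem}

We use only standard properties of noisy influences. They are convex in $F$, lie in $[0,1]$, respect permutations of $K$, and satisfy $\sum_\kappa\Inf_\kappa(F)\le|\mathcal M|/\vartheta$. In particular, the set $\Lambda(F)=\{\kappa:\Inf_\kappa(F)\ge\tau/2\}$ has size at most $B=2|\mathcal M|/(\vartheta\tau)$.

Choose $\eta\in(0,1/2)$ with $\sdp(J)-4\eta\ge c$ and $\opt(J)+5\eta\le s$. Take $\tau$ and $B$ as above; they do not depend on $K$. Apply Theorem~\ref{thm:ug} with $\eps=\eta/r$ and $\delta=\frac12(\eta\tau/(2B))^2$, and take $\mathcal D$ for the resulting $K$.

\paragraph{Variables.}
There is one \emph{block} for each $(U,M,i)\in Q^t\times\mathcal A\times[N]$. Its \emph{type} is the linear part of $M_U$. The variables of a block are the pairs $(v,z)\in V\times\Sigma^K$, with $(v+\kappa,z)$ identified with $(v,z(\cdot+\kappa))$ for all $\kappa\in K$. Each block has the same constant number $b$ of variables, so $N\le n=O(N^{3t+1})$. An assignment gives each block a table $\Theta(v,z)$.

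\paragraph{The test for $y$.}
Sample a center and $(R;z_1,z_2,\dots)\sim\mathcal D$. Independently for each position $j$, sample a $y$-neighbor $L_j+v_j$, where $L_j$ is linear and $v_j\in V$, and a uniform block of type $L_j$. Apply $R$ to the variables $(v_j,z_j)$ of these blocks. Let $\mathrm{acc}_y(\sigma)$ be the probability that $\sigma$ satisfies this constraint.

For $f$ from Theorem~\ref{thm:ug}(i), give each block of type $L$ the table $\Theta(v,z)=z(f(L+v))$. This respects the identifications. It passes with probability at least $\sdp(J)-\eta-r\eps=\sdp(J)-2\eta$.

\paragraph{Sparsification.}
We sample constraints, in the manner of Trevisan~\cite{Tre}. Make the random choices of the test $Dn$ times independently, and use the same samples for all $y$. For a large constant $D$, Hoeffding's inequality and a union bound over the $2^Nq^n$ pairs $(y,\sigma)$ show that, with probability $1-o(1)$, all sampled values are within $\eta$ of $\mathrm{acc}_y(\sigma)$.

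By Fact~\ref{fact:local}, the blocks used by a sample do not depend on $y$, and each is uniform. Delete a sample if it uses a block used by more than $D'$ other samples, uses a block twice, or shares two blocks with another sample. The first event has probability at most $r^2Db/D'$. Each type has at least $N$ blocks, so the other two events have probability $O(1/N)$. For a large constant $D'$, at most an $\eta$-fraction is deleted with probability at least $1/2$.

Fix an outcome with both properties, and let $I_y$ be the resulting instance. Then
\begin{equation}\label{eq:sample}
 |\val_{I_y}(\sigma)-\mathrm{acc}_y(\sigma)|\le2\eta\qquad\text{for all }y,\sigma.
\end{equation}
Properties 1 and 3 of Theorem~\ref{thm:lower} follow. Each constraint of $I_y$ depends on at most $t$ bits of $y$.

\subsection{The Recovery Procedure}

\begin{lemma}\label{lem:recover}
There is a map $(\sigma,\omega)\mapsto f_{\sigma,\omega}$ from assignments and a random seed $\omega$ to labelings such that:
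\begin{enumerate}
\item $\E_\omega\dist(f_{\sigma,\omega},f_{\sigma',\omega})\le b\,\Ham(\sigma,\sigma')/n$.
\item If $\mathrm{acc}_y(\sigma)\ge\opt(J)+2\eta$, then $\Pr_\omega[\coll_y(f_{\sigma,\omega})\ge\delta]\ge\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
The seed chooses a uniform block of each type and a uniform ordering of $K$. Let $\Theta$ be the table of the chosen block of type $L$. For each $v$ in a fixed set of representatives of $V/K$, let $f(L+v)$ be the first element of $\Lambda(\Theta(v,\cdot))$, or $0$ if this set is empty. Extend $f$ by $f(P+\kappa)=f(P)+\kappa$. Use a fixed labeling on maps whose linear part is not a type.

The labels for type $L$ depend on $\sigma$ only through the chosen block. For a random center $(U,M)$, the chosen block of the type of $M_U$ is uniform among all $n/b$ blocks. This proves the first claim.

For the second, the identifications give $\Lambda(\Theta(v+\kappa,\cdot))=\Lambda(\Theta(v,\cdot))+\kappa$. So, given the block, $f(L+v)$ is uniform in $\Lambda(\Theta(v,\cdot))$ whenever this set is nonempty, for every $v\in V$.

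For each center, let $F(z)$ be the average of $\Theta(v,z)$ over a $y$-neighbor $L+v$ and a uniform block of type $L$. Conditioned on the center, our test is the test of Theorem~\ref{thm:dict} applied to $F$. Thus at least an $\eta$-fraction of the centers have some $\kappa$ with $\Inf_\kappa(F)\ge\tau$. By convexity, $\kappa\in\Lambda(\Theta(v,\cdot))$ with probability at least $\tau/2$. A random neighbor of such a center therefore gets label $\kappa$ with probability at least $\tau/(2B)$. By Jensen's inequality, $\E_\omega\coll_y(f_{\sigma,\omega})\ge(\eta\tau/(2B))^2=2\delta$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
It remains to prove Property 2. Put $\delta_0=1/(6t+4)$ and $\xi=\eta\delta\gamma/(2b)$. Then $n^{1-\delta_0}\ge n/\sqrt N$ for large $N$. Suppose that Property 2 fails for $A$.

Sample $(y,y')$ as in Lemma~\ref{lem:lists} with $\rho=N^{-2/3}$. The instances $I_y$ and $I_{y'}$ differ in at most $t\rho Dn$ entries in expectation. With probability $1-o(1)$, they differ in at most $n/\sqrt N$ entries and $\Ham(y,y')\le\gamma N$. Given $(y,y')$, sample $(\sigma,\sigma')$ from an optimal coupling of $A(I_y)$ and $A(I_{y'})$. Then $\E\Ham(\sigma,\sigma')\le(\xi+o(1))n$.

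Sample $\omega$ independently, and put $f=f_{\sigma,\omega}$ and $f'=f_{\sigma',\omega}$. By~\eqref{eq:sample}, $\E\mathrm{acc}_y(\sigma)\ge\opt(J)+3\eta$. So $\mathrm{acc}_y(\sigma)\ge\opt(J)+2\eta$ with probability at least $\eta$. Lemma~\ref{lem:recover} gives
\[
 \Pr[\coll_y(f)\ge\delta]\ge\eta\delta,\qquad
 \Pr[\dist(f,f')>\gamma]\le\eta\delta/2+o(1).
\]
By Theorem~\ref{thm:ug}(ii), with probability at least $\eta\delta/2-o(1)$, the lists $L(y,f)$ and $L(y',f')$ share a message within distance $N/4$ of both $y$ and $y'$.

Now fix $\omega$. Given $(y,y')$, these lists are a coupling of the laws of $L(y,f_{A(I_y),\omega})$ and $L(y',f_{A(I_{y'}),\omega})$. Lemma~\ref{lem:lists} bounds the same probability by $N^{O(1)}e^{-N^{1/3}/8}=o(1)$. This is a contradiction for large $N$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:cut}}

For Theorem~\ref{thm:main}(a), take a supporting line $x\mapsto\alpha x-\beta$ of $s_\Gamma$ at $c$. Then $\alpha\ge0$, and $\opt(I)\ge s_\Gamma(\sdp(I))\ge\alpha\,\sdp(I)-\beta$ for all $I$. Apply Theorem~\ref{thm:alg} with $\eps=s_\Gamma(c)-s$.

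For (b), continuity gives $c'>c$ with $s_\Gamma(c')<s$. Hence there is an instance $J$ as in Theorem~\ref{thm:lower}. Deleting the entries where $I_y$ and $I_{y'}$ differ leaves a common subinstance. One of these two deletions moves the output by at least $\xi n/2$.

For ratios, let $\alpha_\Gamma=\inf_I\opt(I)/\sdp(I)$, over instances with $\sdp(I)>0$. Discard the constraints that are individually unsatisfiable, so that $\opt(I)\ge q^{-r}$ if any constraint remains. Theorem~\ref{thm:alg} with $\alpha=\alpha_\Gamma$ and $\beta=0$ then gives every ratio below $\alpha_\Gamma$. For a ratio $\alpha>\alpha_\Gamma$, choose $J$ and $c<\sdp(J)$ with $\opt(J)<\alpha c$. An $\alpha$-approximation is a $(c,\alpha c)$-algorithm, so Theorem~\ref{thm:lower} applies.

For maximum cut, $\alpha_\Gamma=\alpha_{\rm GW}$ by~\cite{GW,FS}, and $J$ can be taken loopless. Property 3 of Theorem~\ref{thm:lower} makes the hard graphs simple. \qed

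\section{Minimum Vertex Cover}

Following Bansal and Khot~\cite{BKh}, we use constraints with only two satisfying assignments. Let $\Gamma_r$ consist of the relations $\{z,-z\}$ for $z\in\{\pm1\}^r$.

\begin{lemma}\label{lem:onebit}
For every $\eps\in(0,1)$, there are $r$ and an instance $J$ of $\Gamma_r$, with no repetitions in its scopes, such that $\sdp(J)>1-\eps$ and $\opt(J)<\eps$.
\end{lemma}
\begin{proof}
Fix a rational $\varrho\in(0,1)$ with $\varrho^2>1-\eps/2$. The variables are the antipodal pairs in $\{\pm1\}^d$, so an assignment is an odd function $g:\{\pm1\}^d\to\{\pm1\}$. A constraint samples a uniform $x$ and independent $\varrho$-correlated copies $x_1,\dots,x_r$, and requires $g(x_1)=\dots=g(x_r)$.

Put $h(x)=\Pr[g(x_1)=1\mid x]$, and let $\mu$ be the measure of $\{h\ge1-\theta\}$. Reverse hypercontractivity~\cite{MORSS} gives
\[
 \theta\ge\Pr[h(x)\ge1-\theta,\ g(x_1)=-1]\ge(\mu/2)^{1/(1-\varrho)}.
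\]
So the value of $g$ is $2\E h^r\le4\theta^{1-\varrho}+2(1-\theta)^r$. For small $\theta$ and then large $r$, this is below $\eps/2$ for every $d$.

Keep only the constraints with $|\langle x_j,x_l\rangle/d-\varrho^2|\le\zeta$ for all $j\ne l$, where $\zeta$ is small. These have distinct variables. For large $d$ they carry at least half of the weight, so the resulting instance $J$ has $\opt(J)<\eps$.

Take a unit vector $v_0\perp\mathbb R^d$ and put $v_{x,a}=(v_0+ax/\sqrt d)/2$. In the local distribution, the $r$ values equal one uniform sign with probability $\varrho^2$, and are independent uniform signs otherwise. The equations~\eqref{eq:sdp} hold up to $\zeta$, and the objective is at least $\varrho^2$. Theorem~\ref{thm:robust} gives $\sdp(J)>1-\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vc}]
Apply Theorem~\ref{thm:lower} to the instance of Lemma~\ref{lem:onebit} for $\eps/3$, with $c=1-\eps/3$ and $s=\eps/3$. Let $G_y$ be the FGLSS conflict graph~\cite{FGLSS} of $I_y$. It has a vertex for each of the two satisfying assignments of each of the $m$ constraints, and an edge between any two inconsistent ones. It has $2m=\Theta(n)$ vertices, bounded degree, and a vertex cover of size at most $(1+\eps/3)m$.

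Let $A'$ be a $(2-\eps)$-approximation. The complement of $A'(G_y)$ is an independent set of expected size at least $2m-(2-\eps)(1+\eps/3)m\ge sm$. Let $A(I_y)$ combine the partial assignments in this set, and give all other variables the value $1$. Then $\E\val_{I_y}(A(I_y))\ge s$.

Take $y$ and $y'$ from Property 2. A variable can change only if it belongs to a changed constraint, or to a constraint on whose vertices the two covers differ. So
\[
 \xi n\le r\big(\EMD(A'(G_y),A'(G_{y'}))+2n^{1-\delta_0}\big).
\]
The two graphs differ in $O(n^{1-\delta_0})$ edges. Passing through their common subgraph one edge at a time, some deletion moves the output by $\Omega(n^{\delta_0})$.
\end{proof}

\section{A Dichotomy for Satisfiable Instances}

A map $F:\Sigma^S\to\Sigma$, with $S$ finite and nonempty, is a \emph{polymorphism} of $\Gamma$ if, for every $R\in\Gamma$,
\begin{equation}\label{eq:pol}
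 (F(g_j))_j\in R\quad\text{whenever}\quad(g_j(z))_j\in R\text{ for all }z\in S.
\end{equation}
For $\pi:S\to S'$, the map $F^\pi(g)=F(g\circ\pi)$ is then also a polymorphism.

\begin{theorem}\label{thm:width}
Let $\Gamma$ be a finite language.
\begin{enumerate}
\item[(i)] \cite{BK16} If $\Gamma$ has bounded width, then for every $\eps>0$ there is $\eta>0$ such that $\sdp(I)\ge1-\eta$ implies $\opt(I)\ge1-\eps$.
\item[(ii)] \cite{BK14,BOP} Otherwise, for some prime $p$, one can assign to each polymorphism $F:\Sigma^S\to\Sigma$ a vector $\lambda_F\in\F_p^S$ with coordinate sum $1$ so that $\lambda_{F^\pi}(b)=\sum_{z\in\pi^{-1}(b)}\lambda_F(z)$ for all $\pi$ and $b$.
\end{enumerate}
\end{theorem}

The rounding theorem behind (i) is stated for cores with unary and binary relations. The usual reduction to that case carries SDP solutions along: add a tuple-valued variable for each constraint, with vectors given by $\mu_e$, and sum vectors along a retraction onto the core. Part (ii) is the standard minion homomorphism to the idempotent affine maps over $\F_p$.

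\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
If $\Gamma$ has bounded width, part (i) gives $\opt(I)\ge1-\eps/2-(1-\sdp(I))/\eta$ for some $\eta>0$ and all $I$. Theorem~\ref{thm:alg} supplies the algorithm.

Otherwise, take $p$ from part (ii) and a code over $\F_p$ from Theorem~\ref{thm:ltc}. Write each code coordinate as the sum of three new unknowns. For $y\in\{0,1\}^N$, the checks and pins become $\Theta(N)$ equations, each on at least three and at most $O(1)$ unknowns. Let $S_e$ be the set of solutions of equation $e$, and let $\pi_u:S_e\to\F_p$ read its unknown $u$. Any two unknowns of $e$ take all $p^2$ pairs of values on $S_e$. So a function on $S_e$ that factors through two different maps $\pi_u$ is constant.

\emph{The instances.}
Create variables $(e,g)$ for $g\in\Sigma^{S_e}$, variables $(u,g)$ for $g\in\Sigma^{\F_p}$, and one \emph{global} variable for each element of $\Sigma$. For each $e$, impose the $\Theta(1)$ constraints~\eqref{eq:pol} on the variables $(e,g)$. In these constraints, replace $(e,g\circ\pi_u)$ by $(u,g)$ for nonconstant $g$, and replace variables indexed by a constant function by the corresponding global variable. Replaced variables remain as isolated variables. Call the result $I_y$.

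We name the elements of $S_e$ by all but their last coordinate. Then all $I_y$ have the same $n=\Theta(N)$ variables, and flipping a bit of $y$ changes $O(1)$ constraints. A solution $x$ of the linear system gives the satisfying assignment $(e,g)\mapsto g(x|_e)$, which respects the replacements.

\emph{The lists.}
An assignment $\sigma$ defines tables $F_e$ and $F_u$, read through the replacements, and $F_u=F_e^{\pi_u}$ for every unknown $u$ of $e$. Put $x_u=\sum_b\lambda_{F_u}(b)\,b$ if $F_u$ is a polymorphism, and $x_u=0$ otherwise. If $\sigma$ satisfies all constraints of $e$, then $x|_e=\sum_{z\in S_e}\lambda_{F_e}(z)\,z$. This is an affine combination of solutions, so $x$ satisfies $e$. Summing triples of unknowns and applying $\Dec$ gives a message.

Let $L(\sigma)$ contain the messages obtained after overwriting the global variables in each of the $q^q$ possible ways. Suppose $\val_{I_y}(\sigma)\ge1-\gamma$ and $\Ham(\sigma,\sigma')\le\gamma n$. Give the global variables of $\sigma'$ their values in $\sigma$. Then $x$ violates $O(\gamma N)$ equations, and the two decoded vectors differ in $O(\gamma N)$ places. For a small constant $\gamma$, Fact~\ref{fact:dec} shows that $L(\sigma)\cap L(\sigma')$ contains a message within distance $N/10$ of $y$.

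\emph{The bound.}
Let $A$ be a $(1,1-\gamma/10)$-algorithm with sensitivity at most $\xi n$ on satisfiable instances. Sample $(y,y')$ as in Lemma~\ref{lem:lists} with $\rho=8\ln(2q^q)/N$, and couple the outputs $\sigma,\sigma'$ optimally. Both instances reach a common subinstance after $O(\Ham(y,y'))$ deletions, and all intermediate instances are satisfiable. So $\E\Ham(\sigma,\sigma')=O(\xi n)$.

For a small constant $\xi$, Markov's inequality shows that, with probability at least $4/5-o(1)$,
\[
 \val_{I_y}(\sigma)\ge1-\gamma,\qquad\Ham(\sigma,\sigma')\le\gamma n,\qquad\Ham(y,y')\le N/10.
\]
The lists then share a message within distance $N/4$ of both $y$ and $y'$. Lemma~\ref{lem:lists} bounds the probability of this by $1/2$, a contradiction.
\end{proof}

\end{document}
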